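\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,latexsym}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\def\A{\mathbb{A}}
\def\fg{\mathfrak{g}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fc{\mathfrak{c}}
\def\fl{\mathfrak{l}}
\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}
\def\fo{\mathfrak{o}}
\def\fp{\mathfrak{p}}
\def\fr{\mathfrak{r}}
\def\fz{\mathfrak{z}}
\def\Ad{\operatorname{Ad}}
\def\WO{\operatorname{WO}}

\begin{document}

\title{Nonvanishing of the Fourier Coefficients of Generic Cusp Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Each nilpotent orbit of a reductive group gives rise to Fourier coefficients of automorphic forms. The largest orbit gives the Whittaker coefficients. We show that a cuspidal representation of a split almost simple group, not of type $E_8$, which has a nonzero Whittaker coefficient has a nonzero Fourier coefficient for every nilpotent orbit. For the adjoint groups of types $C_n$ and $D_n$ the same is true for every rational form of every orbit. For generic cuspidal representations of these groups this answers a question of Gomez, Gourevitch and Sahi.
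\end{abstract}

\maketitle

\section{Introduction and Main Results}\label{intro}

Let $F$ be a number field, $\A$ its ring of adeles, and $\psi$ a nontrivial character of $F\backslash\A$. Let $G$ be a split almost simple group over $F$, with adjoint group $G_{ad}$, Lie algebra $\fg$ and Killing form $\kappa$. Suppose that $R=\exp\fr$ is a unipotent subgroup of $G$, and that $\xi\in\fg(F)$ is orthogonal to $[\fr,\fr]$. Then $\psi_\xi(\exp Y)=\psi(\kappa(\xi,Y))$ is a character of $R(F)\backslash R(\A)$, and for an automorphic form $\varphi$ we put
$$\varphi^{R,\xi}(g)=\int\limits_{R(F)\backslash R(\A)}\varphi(rg)\,\psi_\xi(r)^{-1}\,dr.$$
Given a nilpotent element $f\in\fg(F)$, choose an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $[h,f]=-2f$. Let $U_h$ be the unipotent group whose Lie algebra is the sum of the eigenspaces of $h$ with eigenvalue at least $2$. The function $\varphi^{U_h,f}$ is the Fourier coefficient of $\varphi$ attached to $f$; see Ginzburg \cite{G}.

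\begin{definition}
For an automorphic representation $\pi$, let $\WO(\pi)$ be the set of nilpotent $f\in\fg(F)$ such that $\varphi^{U_h,f}\ne0$ for some $\varphi$ in $\pi$. We call $\pi$ generic if $\WO(\pi)$ contains a regular nilpotent element.
\end{definition}

The set $\WO(\pi)$ is a union of $G(F)$-orbits. Most work on it concerns its maximal orbits. Gomez, Gourevitch and Sahi ask which smaller orbits it contains (\cite{G-G-S2}, Section~1.3, Question~6). For $GL_n$ they prove that all of them occur. The analogous question over a $p$-adic field has recently been answered for all reductive groups by Deng \cite{D}. His proof uses the local character expansion, for which there is no substitute over a number field.

Globally, only partial results are known outside type $A$, even for generic $\pi$. The deformation method of \cite{G-G-S1, G-G-S2} passes from the regular orbit to the orbits which are regular in a Levi subalgebra. As is pointed out in \cite{G-G-S1}, it can never pass from a larger orbit to a distinguished one. Jiang, Liu and Savin \cite{J-L-S} show that certain non-special orbits force larger ones to occur, and this gives some distinguished orbits, such as $G_2(a_1)$. For quasi-split unitary groups, Jiang and Zhang \cite{J-Z} conjecture that a generic cuspidal representation has a nonzero subregular coefficient, and they prove this for $U(2,2)$.

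The problem, then, is to decide whether a generic cusp form can miss any orbit. We prove the following.

\begin{theorem}\label{th1}
Suppose that $G$ is not of type $E_8$, and let $\pi$ be a generic cuspidal representation of $G(\A)$. Then $\WO(\pi)$ meets every nilpotent orbit of $G(\overline F)$.
\end{theorem}

For the classical groups we can also prescribe the rational form of the orbit. In the next statement, Jordan blocks refer to the standard representation of $\fg$.

\begin{theorem}\label{th2}
Suppose that $G$ is of classical type. Let $\pi$ be a generic cuspidal representation of $G(\A)$, and let $f\in\fg(F)$ be nilpotent. In type $B_n$ assume that the largest Jordan blocks of $f$ have even size, or that one of them is nondegenerate with split orthogonal complement. Then $\WO(\pi)$ contains a $G_{ad}(F)$-conjugate of $f$. In particular, if $G$ is adjoint of type $C_n$ or $D_n$, then $\WO(\pi)$ contains every nilpotent element of $\fg(F)$.
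\end{theorem}

For example, a generic cuspidal representation of $PGSp_{2n}(\A)$ has a nonzero Siegel Fourier coefficient for every nondegenerate quadratic form in $n$ variables. The simplest elements excluded in type $B_n$ have partition $(2n-1,1,1)$ and are centralized by an anisotropic $SO_2$. Their coefficients are sums of Bessel periods, so, as in \cite{J-Z}, they lead to a nonvanishing problem for central $L$-values. We do not settle this case. Nor do we settle type $E_8$; the obstacle is described at the end of the paper.

The proofs have a common starting point. One begins with an element $f$ which is regular in a Levi subalgebra, and whose coefficient is nonzero because $\pi$ is generic. One then shows that this coefficient is large enough to be expanded in other directions. Section~\ref{exchange} collects the facts on root exchange which we need. In Section~\ref{classical} we prove Theorem~\ref{th2}. There the coefficient is viewed as a function on the centralizer of $f$. It has a component in the most continuous part of the spectrum, and so it inherits all the Fourier coefficients of Borel Eisenstein series. In the exceptional groups the centralizers are too small for this. In Section~\ref{distinguished} we expand the coefficient in two ways, along a maximal parabolic subgroup and along its opposite. We do so on vectors which transform by a fixed character of a congruence subgroup at one finite place. The character is chosen so that the first expansion contains a nonzero Whittaker coefficient, while each term which can contribute to the second belongs to the desired orbit. Section~\ref{remaining} completes the proof of Theorem~\ref{th1}.

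Several of the tools have earlier sources. Root exchange and the tower of constant terms in Lemma~\ref{tower} go back to Ginzburg, Rallis and Soudry \cite{G-R-S2}, and the deformation in Lemma~\ref{deform} is that of \cite{G-G-S1, G-G-S2}. Compositions of Fourier coefficients on symplectic groups were studied in \cite{G-R-S1} and by Jiang and Liu \cite{J-L}. Two expansions of a single coefficient along associate parabolic subgroups are compared in Friedberg and Ginzburg \cite{F-G}. Vectors of the kind used in Section~\ref{distinguished} appear in Rodier \cite{R} and M\oe glin and Waldspurger \cite{M-W1}, and were applied to automorphic periods by Nelson and Venkatesh \cite{N-V}.

\section{Exchanging Roots}\label{exchange}

All subgroups, subspaces and elements of $\fg$ are taken over $F$. Pull $\pi$ back to the simply connected cover of $G$, which from now on we call $G$, and let $\Pi$ be the sum of its conjugates under $G_{ad}(F)$. This is a $G(\A)$-stable space of smooth cusp forms, and $\WO(\Pi)=G_{ad}(F)\cdot\WO(\pi)$. It suffices to treat $\Pi$. We say that a pair $(R,\xi)$ \emph{occurs} if $\varphi^{R,\xi}\ne0$ for some $\varphi\in\Pi$.

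Fix a Borel subgroup $B=TN$, with Lie algebras $\fb\supset\fn$, and let $f_0=\sum e_{-\alpha}$ be a sum of root vectors for the negatives of the simple roots. The generic characters of $N$ form one orbit under $T_{ad}(F)$, so $(N,f_0)$ occurs.

We write $\fz(Y)$ for the centralizer of $Y$ in $\fg$. An element $S$ is called rational semisimple if it acts diagonalizably on $\fg$ with eigenvalues in $\mathbb Q$. We call these eigenvalues $S$-weights, and write $\fg^S_i$, $\fg^S_{>i}$ and so on for the corresponding subspaces.

Let $S$ be rational semisimple, let $\xi\in\fg^S_{\ge-2}$, and let $\fm$ be an $S$-stable subalgebra of $\fg^S_{>0}$. Assume that
\begin{equation}\label{adm}
\kappa\big(\xi,[\fm,\fm+\fg^S_{\ge1}]\big)=0.
\end{equation}
Define an alternating form on $\fg^S_1$ by $\omega(Y,Y')=\kappa(\xi,[Y,Y'])$. If $\xi_{-2}$ is the component of $\xi$ of weight $-2$, the radical of $\omega$ is $\fz(\xi_{-2})\cap\fg_1^S$. It contains $\fm\cap\fg_1^S$. For an isotropic subspace $\fa\subset\fg_1^S$ put
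$$R=\exp(\fm+\fg^S_{>1}),\qquad R_\fa=\exp(\fm+\fa+\fg^S_{>1}).$$
Then $R$ is normal in $R_\fa$ with abelian quotient, and $\psi_\xi$ is a character of $R_\fa$. The characters of $R_\fa(F)\backslash R_\fa(\A)$ which agree with it on $R$ are the $\psi_{\xi+\eta}$, where $\eta\in\fg^S_{-1}$ is orthogonal to $\fm$. For $Y\in\fg_1^S$ the element $\exp Y$ normalizes $R_\fa$. By \eqref{adm} and a comparison of weights,
\begin{equation}\label{conj}
\psi_{\Ad(\exp Y)(\xi+\eta)}=\psi_{\xi+\eta+[Y,\xi_{-2}]}\qquad\text{on } R_\fa.
\end{equation}

\begin{lemma}\label{onestep}
If $(R_\fa,\xi)$ occurs, then so does $(R,\xi)$. The converse holds if the intersection of $\fa$ with the radical of $\omega$ lies in $\fm$.
\end{lemma}

\begin{proof}
The first assertion is clear. For the second, expand $\varphi^{R,\xi}$ along $R_\fa/R$. Some pair $(R_\fa,\xi+\eta)$ occurs. By hypothesis every linear form on $\fa$ which vanishes on $\fa\cap\fm$ is of the form $\omega(Y,\cdot)$. Hence by \eqref{conj} we may remove $\eta$ by conjugating with an element of $G(F)$.
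\end{proof}

We now let $S$ vary. Fix a triple $(e,h,f)$ with centralizer $\fc$, a rational semisimple element $Z\in\fc$, and a rational number $\tau>0$. Put $S_t=h+tZ$. Let $\xi=f+x$, where $x\in\fg^Z_{<0}\cap\fg^{S_\tau}_{\ge-2}$. Let $\fm$ be a $Z$-stable subalgebra of $\fc\cap\fg^Z_{>0}$ such that \eqref{adm} holds for $S=S_t$ whenever $0<t\le\tau$. Put
$$R_t=\exp(\fm+\fg^{S_t}_{>1}).$$
This group changes at only finitely many values of $t$. For small $t>0$ it equals
$$R_{0+}=\exp\big(\fm+(\fg^h_1\cap\fg^Z_{>0})+\fg^h_{\ge2}\big).$$

\begin{lemma}\label{deform}
(i)~If $(R_\tau,\xi)$ occurs, then $(R_t,\xi)$ occurs for all $0<t\le\tau$, and $f\in\WO(\Pi)$.

(ii)~Suppose that $\fz(f)\cap\fg_1^{S_t}\subset\fm$ for all $0<t<\tau$. If $(R_{0+},\xi)$ occurs, then so does $(R_\tau,\xi)$.
\end{lemma}

\begin{proof}
Fix $0<t\le\tau$, and let $\fa^+$ and $\fa^-$ be the parts of $\fg_1^{S_t}$ of positive and negative $Z$-weight. For small $\epsilon>0$ we have $R_{t\pm\epsilon}=(R_t)_{\fa^\pm}$. The $Z$-weights of $\xi$ are at most zero, so $\fa^-$ is isotropic.

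Let $Y\ne0$ lie in the radical of $\omega$. Its component of largest $Z$-weight commutes with $f$. This component therefore has $h$-weight at most zero, and so has positive $Z$-weight. Thus $\fa^-$ meets the radical trivially. By Lemma~\ref{onestep}, occurrence at $t$ is equivalent to occurrence at $t-\epsilon$.

If $t<\tau$, then $\xi_{-2}=f$, so $\fa^+$ is isotropic too. Occurrence at $t+\epsilon$ then implies occurrence at $t$, and the converse holds under the hypothesis of (ii). This proves everything except that $f\in\WO(\Pi)$. For that, note that $U_h$ is normal in $R_{0+}$, and that $\psi_\xi=\psi_f$ on $U_h$ because the $h$-weights of $x$ exceed $-2$.
\end{proof}

We shall also use the following standard fact. If $H$ is a semisimple group centralizing $(e,h,f)$, then $g\mapsto\varphi^{U_h,f}(ug)$ is rapidly decreasing on $H(F)\backslash H(\A)$, uniformly for $u\in\exp\fg^h_{\ge1}(\A)$. Indeed, a cusp form is bounded by a multiple of any negative power of the modular function of any Borel subgroup. One applies this to the finitely many Borel subgroups which contain $\exp\fg^h_{\ge1}$, a fixed Borel subgroup of $H$, and a fixed maximal torus compatible with both. The groups $H$ which arise below are all split.

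\section{The Classical Groups}\label{classical}

We begin with a statement about an arbitrary split simply connected semisimple group $H$. Let $\widetilde H$ be either $H(\A)$ or, when $H$ is symplectic, its metaplectic double cover. In the second case all functions on $\widetilde H$ are understood to be genuine.

\begin{lemma}\label{spectral}
Let $\mathcal V$ be a space of smooth rapidly decreasing functions on $H(F)\backslash\widetilde H$ which is stable under right translation. Suppose that the constant term along a maximal unipotent subgroup is not identically zero on $\mathcal V$. Then for every unipotent subgroup $R$ of $H$ and every character $\psi_R$ of $R(F)\backslash R(\A)$, the Fourier coefficient along $(R,\psi_R)$ is not identically zero on $\mathcal V$.
\end{lemma}

\begin{proof}
Choose a Borel subgroup $T_HN_H$ with $R\subset N_H$. For a character $\chi$ of $T_H(F)\backslash T_H(\A)$ let $I(\chi)$ be the principal series, twisted by the Weil factor in the metaplectic case. For $\phi\in I(\chi)$ let $E(\phi)$ be the Eisenstein series.

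We first show that the $(R,\psi_R)$-coefficient of $E(\phi)$ is not identically zero when $\chi$ is in the domain of convergence. The set $R(F)\backslash N_H(F)$ is discrete in $R(\A)\backslash N_H(\A)$. Sum over it the translates of a continuous $(R,\psi_R)$-equivariant function with small support modulo $R(\A)$. We obtain a function $\vartheta$ on $N_H(F)\backslash N_H(\A)$ with $\vartheta(1)=1$, and $\vartheta$ is orthogonal to every function whose $(R,\psi_R)$-coefficient vanishes. If $\phi$ is supported on the big cell at one place, and $w_0$ is the long Weyl element, then
$$\int\limits_{N_H(F)\backslash N_H(\A)}E(\phi)(n)\,\overline{\vartheta(n)}\,dn=\int\limits_{N_H(\A)}\phi(w_0n)\,\overline{\vartheta(n)}\,dn.$$
Take $\phi$ spherical outside a large finite set of places. At the places in this set, take $\phi_v(w_0n)$ to be nonnegative, of integral one, and supported near $n=1$. As the set grows and the supports shrink, the right hand side tends to $\overline{\vartheta(1)}=1$, by the absolute convergence of the intertwining integral. This proves the claim. By meromorphic continuation, the coefficient is nonzero for almost all unitary $\chi$.

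By the spectral decomposition (\cite{M-W2}, Chapter VI), we have $L^2(H(F)\backslash\widetilde H)=L_0\oplus L_1$. Here $L_0$ is the direct integral of the $I(\chi)$ over the Weyl orbits of unitary $\chi$, and $L_1$ is built from the discrete spectra of the larger Levi subgroups. The infinitesimal characters in $L_1$ lie in countably many families of dimension less than the rank of $H$. These families have measure zero for $L_0$, so $L_0$ and $L_1$ are disjoint.

Next, for $\chi$ outside a null set, all the $\chi_v$ are regular, and $I(\chi)$ is irreducible by Bruhat's theorem. If $I(\chi)\cong I(\chi')$, then $\chi'_v=w_v\chi_v$ for Weyl elements $w_v$. Unless all the $w_v$ are equal, this imposes on $\chi$ one of countably many nontrivial analytic conditions. Hence $L_0$ is multiplicity free, and its closed invariant subspaces correspond to measurable sets of Weyl orbits.

Let $\mathcal P$ be the closed span of the Poincar\'e series formed from compactly supported functions on $(R(\A),\psi_R)\backslash\widetilde H$. By disjointness, $\mathcal P$ contains its projection to $L_0$. By the first part of the proof, this projection corresponds to a set of full measure. Thus $\mathcal P\supset L_0$.

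If the $(R,\psi_R)$-coefficient vanished on $\mathcal V$, then $\mathcal V$ would be orthogonal to $\mathcal P$, and hence to $E(\phi)$ for all unitary $\chi$. Because of the rapid decay, this orthogonality would continue to the domain of convergence. Unfolding there and applying Mellin inversion, we would find that the constant term along $N_H$ vanishes on $\mathcal V$. This contradicts the hypothesis.
\end{proof}

Now let $G$ be of type $B_n$, $C_n$ or $D_n$, with simple roots $\alpha_i=\varepsilon_i-\varepsilon_{i+1}$ for $i<n$. Let $0\le k\le n-1$, with $k\le n-2$ in type $D_n$. Put $f_k=\sum_{i>k}e_{-\alpha_i}$, and complete it to a triple $(e_k,h_k,f_k)$ in the corresponding standard Levi subalgebra, with $h_k$ in the Lie algebra of $T$. In the standard representation $f_k$ has a single nontrivial Jordan block. Its size $\lambda$ is $2(n-k)+1$, $2(n-k)$ or $2(n-k)-1$, according to the type. The orthogonal complement $W_k$ of this block is split, and the centralizer $\fc_k$ of the triple is the Lie algebra of the isometry group of $W_k$.

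Choose a small rational number $\delta>0$, and put $Z_0=0$ and $Z_k=\varepsilon_k^\vee+\delta Z_{k-1}$. Then $Z_k$ is regular in $\fc_k$, so $\fm_k=\fc_k\cap\fg^{Z_k}_{>0}$ is the Lie algebra of a maximal unipotent subgroup. Write $R^{(k)}_t$ for the groups of Lemma~\ref{deform} formed from $h_k$, $Z_k$ and $\fm_k$.

\begin{lemma}\label{tower}
For $k\ge1$ and $0<t\le\lambda+1$, the pair $(R^{(k)}_t,f_{k-1})$ occurs. In particular, $(R^{(k)}_{0+},f_k)$ occurs.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{deform}(i) with $x=e_{-\alpha_k}$ and $\tau=\lambda+1$. The element $x$ has $h_k$-weight $\lambda-1\ge1$ and $Z_k$-weight $-1$. In particular it defines the trivial character of $R^{(k)}_t$ for $t\le1$, so the first assertion implies the second.

Write $\fm_k=\fm_{k-1}\oplus\fm'$, where $\fm'$ has positive $\varepsilon_k^\vee$-weights. Since $\fc_{k-1}$ centralizes both $f_k$ and $f_{k-1}$, it centralizes $x$. The space $[x,\fm']$ has $S_t$-weights at least $\lambda-1-O(\delta)>0$, so it is orthogonal to $\fg^{S_t}_{>0}$. This verifies \eqref{adm}.

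Finally, $S_\tau=h_{k-1}+\tau\delta Z_{k-1}$, and $\fm'$ has $S_\tau$-weights greater than one. Hence $R^{(k)}_\tau=R^{(k-1)}_{\tau\delta}$ if $k>1$, and $R^{(1)}_\tau=N$. So $(R^{(k)}_\tau,f_{k-1})$ occurs, by induction if $k>1$ and by genericity if $k=1$.
\end{proof}

The algebra $\fc_k$ is semisimple unless it is $\mathfrak{so}_2$. In the semisimple case let $H$ be the corresponding simply connected group. We attach to $\Pi$ a space $\mathcal V$ to which Lemma~\ref{spectral} applies. In the orthogonal cases $\fg_1^{h_k}=0$, and we let $\mathcal V$ consist of the restrictions of the functions $\varphi^{U_{h_k},f_k}$ to $H(\A)$.

In the symplectic case we use Fourier--Jacobi coefficients, as in Ikeda \cite{I}. The group $\exp\fg^{h_k}_{\ge1}$ maps onto the Heisenberg group $\mathcal H$ of $\fg_1^{h_k}\cong W_k$. Let $\rho$ be the Weil representation of $\mathcal H(\A)\rtimes\widetilde H$ on a Schwartz space, and let $\theta$ be the theta functional. Each smooth function on $\mathcal H(F)\backslash\mathcal H(\A)$ with central character $\psi$ equals $u\mapsto\theta(\rho(u)\beta)$ for a unique Schwartz function $\beta$. We may therefore define a function $A_\varphi$ on $H(F)\backslash\widetilde H$, with values in the Schwartz space, by
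$$\varphi^{U_{h_k},f_k}(ug)=\theta\big(\rho(ug)A_\varphi(g)\big),\qquad u\in\mathcal H(\A).$$
Translating $\varphi$ by $u\in\exp\fg^{h_k}_{\ge1}(\A)$ replaces $A_\varphi$ by $\rho(u)A_\varphi$. Let $\mathcal V$ be the span of the functions $g\mapsto\langle A_\varphi(g),\beta\rangle$. In all cases $\mathcal V$ is stable under translation and consists of rapidly decreasing functions.

\begin{lemma}\label{jacobi}
Let $Z\in\fc_k$ be rational semisimple, let $\fm\subset\fc_k\cap\fg^Z_{>0}$ be a subalgebra, and let $x\in\fc_k$ be orthogonal to $[\fm,\fm]$. Form $R_{0+}$ from $h_k$, $Z$ and $\fm$. Then $(R_{0+},f_k+x)$ occurs if and only if the coefficient along $(\exp\fm,\psi_x)$ is nonzero on $\mathcal V$.
\end{lemma}

\begin{proof}
Only the symplectic case needs proof. Let $\fa=\fg_1^{h_k}\cap\fg^Z_{>0}$, and let $\theta_\fa\ne0$ be the average of $\theta$ over $\fa(F)\backslash\fa(\A)$. The group $M=\exp\fm$ acts unipotently on $\fa$ and trivially on $\fa^\perp/\fa$. By the formulas for the mixed model of $\rho$, the functional $\theta_\fa$ is invariant under $M(\A)$. Hence
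$$\varphi^{R_{0+},f_k+x}(1)=\theta_\fa(\beta_\varphi),\qquad\text{where}\quad\beta_\varphi=\int\limits_{M(F)\backslash M(\A)}A_\varphi(m)\,\psi_x(m)^{-1}\,dm.$$
The vectors $\beta_\varphi$ form a space stable under $\mathcal H(\A)$. No nonzero Schwartz function is killed by all the $\mathcal H(\A)$-translates of $\theta_\fa$. So $\theta_\fa$ vanishes on this space only if the space is zero.
\end{proof}

\begin{proposition}\label{propclass}
Theorem~\ref{th2} holds, and Theorem~\ref{th1} holds for groups of classical type.
\end{proposition}

\begin{proof}
In type $A$ every nilpotent element is $G_{ad}(F)$-conjugate to a partial sum $f$ of $f_0$. If $(e,h,f)$ is the standard triple, Lemma~\ref{deform}(i) applies with $\xi=f_0$, $\fm=0$, $\tau=1$ and $h+Z$ equal to the sum of the positive coroots. So we may assume that $G$ is symplectic or orthogonal, and that $f\ne0$. Let $\lambda$ be the size of a largest Jordan block of $f$.

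Suppose first that $\lambda$ is even in the symplectic case, or odd in the orthogonal case. Then we can split off a nondegenerate block $V_\lambda$ of size $\lambda$. Its complement is automatically split in types $C_n$ and $D_n$, and in type $B_n$ we may take it to be split by hypothesis. After conjugation by $G_{ad}(F)$ we have $f=f_k+x$, where $x\in\fc_k$ is nilpotent with Jordan blocks of size at most $\lambda$. If $x=0$ we are done by Lemma~\ref{tower}, or by genericity when $k=0$.

Otherwise $\fc_k$ is semisimple. Let $Z\in\fc_k$ be the semisimple element of a triple for $x$, and put $\fm=\fc_k\cap\fg^Z_{\ge2}$. By Lemmas~\ref{tower} and \ref{jacobi}, the space $\mathcal V$ has a nonzero constant term along a maximal unipotent subgroup. By Lemmas~\ref{spectral} and \ref{jacobi}, the pair $(R_{0+},f_k+x)$ formed from $Z$ and $\fm$ occurs.

We apply Lemma~\ref{deform}(ii) with $\tau=1$. To check \eqref{adm}, note that $f_k$ commutes with $\fm$, and that the projection of $[\fm,\fm+\fg^{S_t}_{\ge1}]$ to $\fc_k$ has $Z$-weights at least $3$. To check the remaining hypothesis, write
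$$\fg=\fg(V_\lambda)\oplus(V_\lambda\otimes W_k)\oplus\fc_k,$$
where $\fg(V_\lambda)$ is the Lie algebra of the isometry group of $V_\lambda$. In the first summand $\fz(f_k)$ has negative $S_t$-weights. In the second its weights are at most $-(\lambda-1)+t(\lambda-1)\le0$. An element of $\fc_k$ of $S_t$-weight $1$, with $t<1$, has $Z$-weight at least $2$ and so lies in $\fm$. We conclude that $(R_1,f)$ occurs. Since $R_1=U_{h_k+Z}$, this says that $f\in\WO(\Pi)$.

Suppose next that $\lambda$ has the other parity. Then $f$ has a pair of blocks $V_\lambda\otimes F^2$, and the centralizer of a triple $(e,h,f)$ contains the algebra $\mathfrak{sl}_2$ acting on $F^2$. Let $(x',Z,x)$ be a triple in this $\mathfrak{sl}_2$. In $f+x$ the pair is replaced by blocks of sizes $\lambda+1$ and $\lambda-1$. Multiplying $x$ by $c\in F^\times$ multiplies the forms on these blocks by $c$. In type $B_n$ we can therefore arrange that the larger block has split complement. By the first case $f+x\in\WO(\Pi)$. Lemma~\ref{deform}(i), with $\fm=0$ and $\tau=1$, gives $f\in\WO(\Pi)$.

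This proves Theorem~\ref{th2}. Every geometric orbit in a split Lie algebra has a rational point. Applying this to $\fg$ and to $\fc_k$, we see that every geometric orbit contains an element to which Theorem~\ref{th2} applies.
\end{proof}

\section{The Distinguished Orbits of the Exceptional Groups}\label{distinguished}

Let $G$ be of type $G_2$, $F_4$, $E_6$ or $E_7$, and let $\mathcal O$ be a distinguished orbit which is not regular. We shall show that $\WO(\Pi)$ meets $\mathcal O$. This statement does not depend on $\psi$, and we will choose $\psi$ below.

Given a simple root $\alpha$, let $Z$ be the corresponding fundamental coweight and put $\fl=\fg^Z_0$. Let $f=f_0-e_{-\alpha}$, and complete it to the standard principal triple $(e,h,f)$ of $\fl$. Let $\fc$ be the centralizer of this triple. We use $S_t=h+tZ$ for both positive and negative $t$. If $\sigma=2-\alpha(h)$, then $S_\sigma$ is the sum of the positive coroots.

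The table below attaches to $\mathcal O$ a root $\alpha$ and a number $\tau$. Simple roots are numbered as in Bourbaki. The second column lists the nodes with label $0$ in the weighted Dynkin diagram of $\mathcal O$; the other labels are $2$ (see Carter \cite{C}, Section~13.1). The last three columns give the dimensions of the irreducible constituents of $\fg^Z_k$ under $(e,h,f)$. These are read off from the heights of the roots.

\begin{center}
\begin{tabular}{l|l|c|c|l|l|l}
$\mathcal O$ & zeros & $\alpha$ & $\tau$ & $k=1$ & $k=2$ & $k=3$\\ \hline
$G_2(a_1)$ & $1$ & $\alpha_2$ & $1$ & $4$ & $1$ & \\
$F_4(a_1)$ & $3$ & $\alpha_4$ & $4$ & $7,1^*$ & $7$ & \\
$F_4(a_2)$ & $1,3$ & $\alpha_1$ & $1$ & $10,4$ & $1$ & \\
$F_4(a_3)$ & $1,3,4$ & $\alpha_2$ & $1$ & $6,4,2$ & $5,1$ & $2$\\
$E_6(a_1)$ & $4$ & $\alpha_1$ & $6$ & $11,5$ & & \\
$E_6(a_3)$ & $2,3,5$ & $\alpha_2$ & $1$ & $10,6,4$ & $1$ & \\
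$E_7(a_1)$ & $4$ & $\alpha_7$ & $10$ & $17,9,1^*$ & & \\
$E_7(a_2)$ & $4,6$ & $\alpha_7$ & $2$ & $17,9,1$ & & \\
$E_7(a_3)$ & $2,3,5$ & $\alpha_1$ & $1$ & $16,10,6$ & $1$ & \\
$E_7(a_4)$ & $2,3,5,6$ & $\alpha_2$ & $2$ & $13,9,7,5,1$ & $7$ & \\
$E_7(a_5)$ & $1,2,3,5,6$ & $\alpha_3$ & $1$ & $10,8,6,4,2$ & $9,5,1$ & $2$
\end{tabular}
\end{center}

\medskip
We need two properties of these data. First, $S_\tau$ is conjugate to the Dynkin element of $\mathcal O$. Indeed, its label at $\alpha$ is $\tau+1-d_1$, where $d_1$ is the first entry in the column $k=1$, and its other labels are $2$. Reflecting repeatedly in nodes with negative label produces the diagram in the second column. For $E_6(a_1)$, for instance, the labels are
$$(-4,2,2,2,2,2)\to(4,2,-2,2,2,2)\to(2,2,2,0,2,2).$$
The long Weyl element of $\fl$ carries $-S_\tau$ to $S_{-\tau}$, and a Dynkin element is conjugate to its negative. So $S_{-\tau}$ is also conjugate to the Dynkin element. In particular its weights are even. The elements of $\fg^{S_{-\tau}}_{-2}$ which lie in $\mathcal O$ form a dense open set, and each of them belongs to a triple with semisimple element $S_{-\tau}$.

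Second, each unstarred entry $d$ in the column $k$ satisfies
\begin{equation}\label{ineq}
d-1-k\tau\ge-2.
\end{equation}
The left hand side is the $S_{-\tau}$-weight of the corresponding vector in $\fz(e)$. In the two starred cases $f$ is even, and $\fc=\fc^-\oplus FZ\oplus\fc^+$ is isomorphic to $\mathfrak{sl}_2$, where $\fc^+$ is the starred constituent.

Put $V_0=\fz(e)\cap\fl$ and $V_+=\fz(e)\cap\fg^Z_{>0}$, and let $V=V_0\oplus V_+=\fz(e)\cap\fb$.

\begin{lemma}\label{point}
There is a nilpotent element $X\in f_0+V(F)$ whose component in $\fg^{S_{-\tau}}_{-2}$ lies in $\mathcal O$. In the starred cases we may also require that the orthogonal projection of $X$ to $\fc$ is $sZ$ with $s\ne0$.
\end{lemma}

\begin{proof}
Let $r$ be the rank of $\fg$. We use the following results of Kostant (\cite{K}, Section~1). The differentials at $f_0$ of the $r$ basic invariant polynomials are linearly independent on $\fb$. The space $V_0$ has dimension $r$, and $f$ is the only nilpotent element of $f+V_0$.

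Let $\mathcal X$ be the variety of nilpotent elements of $f_0+V$. The decomposition $\fg=[f,\fg]\oplus\fz(e)$ is graded by $S_\sigma$, so $\fb=[f,\fn]+V$. Hence $\fb=[f+ce_{-\alpha},\fn]+V$ for generic $c$. Conjugating by the torus generated by $Z$, we get the same equality for $c=1$. The differentials of the invariants vanish on $[f_0,\fg]$, so they are independent on $V$. Thus $\mathcal X$ is smooth at $f_0$, of dimension $\dim V_+$. Its tangent space there contains $Z$, because $[f_0,\fg]$ contains the Lie algebra of $T$.

Let $\mathbb G_m$ act on $\fg^{S_\sigma}_i$ with weight $i+2$. This action contracts $\mathcal X$ to the smooth point $f_0$, so $\mathcal X$ is an affine space. The projection $p:\mathcal X\to V_+$ is equivariant. A point of $p^{-1}(0)$ lies in the parabolic subalgebra $\fg^Z_{\le0}$, and its Levi component is a nilpotent element of $f+V_0$. So $p^{-1}(0)=\{f_0\}$. It follows that $p$ is finite, and hence surjective.

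The component of $X\in\mathcal X$ in $\fg^{S_{-\tau}}_{-2}$ is $f$ plus the corresponding component of $p(X)$. The affine space $f+(V_+\cap\fg^{S_{-\tau}}_{-2})$ is a transversal slice at $f$ for the action of the centralizer of $S_{-\tau}$ on $\fg^{S_{-\tau}}_{-2}$. So it meets $\mathcal O$, and the first assertion follows.

In the starred cases write the projection of $X$ to $\fc$ as $sZ+y$ with $y\in\fc^+$. Since $Z$ is tangent to $\mathcal X$, the function $s$ is not identically zero. The group $\exp\fc^+$ acts on $\mathcal X$, and each of its orbits in $\{s\ne0\}$ contains exactly one point with $y=0$. Hence $\{s\ne0,\ y=0\}$ is irreducible of dimension $\dim V_+-1$, and its rational points are dense. Because $p$ is finite, the image of this set is dense in the hyperplane of $V_+$ orthogonal to $\fc$. This hyperplane has $V_+\cap\fg^{S_{-\tau}}_{-2}$ as a graded summand, and the second assertion follows.
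\end{proof}

Fix such an $X$, and note that $X\in f+\fz(e)$. By \cite{K}, Theorem~1.2, we have $X=\Ad(n)f_0$ for some $n\in N(F)$. Let $X_{-2}$ be the component of $X$ in $\fg^{S_{-\tau}}_{-2}$. Choose a polynomial $\Delta$ on this space which vanishes outside $\mathcal O$ and has $\Delta(X_{-2})=1$. Choose also an additive character $\psi_0$, and a form $\varphi_0\in\Pi$ whose Whittaker coefficient for $\psi_0$ and $f_0$ is nonzero at the identity.

Let $v$ be a finite place of large residue characteristic, with ring of integers $\fo$ and maximal ideal $\fp=\varpi\fo$. We require that $\varphi_0$ and $\psi_0$ be unramified at $v$, that $X$, $n$ and $\Delta$ be integral, and that $s$ be a unit in the starred cases. We also require that $\kappa$, and the finitely many subspaces and direct sum decompositions formed from $e$, $f$ and the $S_t$, have good reduction. Choose $a\in F$ of valuation $-2$ at $v$, and put $\psi(x)=\psi_0(ax)$. Then $\psi_v$ has conductor $\fp^2$.

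Let $K=\exp(\varpi\fg(\fo))$ be the first congruence subgroup of $G(\fo)$. It has the character
$$\chi_X(\exp Y)=\psi_v(\kappa(X,Y)).$$
Let $\Pi_X$ be the space of $\varphi\in\Pi$ on which $K$ acts by $\chi_X$. This space is stable under $G(\A^v)$, where $\A^v$ denotes the adeles away from $v$. Call a pair $(R,\xi)$ \emph{visible} if $\varphi^{R,\xi}(1)\ne0$ for some $\varphi\in\Pi_X$. Comparing the two actions of $R(F_v)\cap K$, we see that a visible pair satisfies
\begin{equation}\label{cong}
\kappa\big(\xi-X,\ \fr(F_v)\cap\fg(\fo)\big)\subset\fp.
\end{equation}

\begin{lemma}\label{start}
The pair $(N,f_0)$ is visible.
\end{lemma}

\begin{proof}
Let $d\in T_{ad}(F)$ take the value $a$ on every simple root, and put $\varphi_1(g)=\varphi_0(dgd^{-1})$. Then $\varphi_1^{N,f_0}(1)\ne0$, and $\varphi_1$ is fixed by $B^-(\fo)$, where $B^-$ is opposite to $B$. We have $K=(K\cap N)(K\cap B^-)$. The character $\chi_{f_0}$ equals $\psi_{f_0}$ on the first factor and is trivial on the second. So projecting $\varphi_1$ to the $\chi_{f_0}$-eigenspace of $K$ does not change the value of its Whittaker coefficient at the identity. Translating the result by $n\in N(\fo)$ gives the required element of $\Pi_X$.
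\end{proof}

The next Lemma is the counterpart of Lemma~\ref{onestep} for visible pairs. We keep the notation of that Lemma, with $S=S_t$. We assume that $\xi=f+x$, where $x\in\fz(e)$ has $S_t$-weights strictly between $-2$ and $-1$, and that $\fm$ is contained in $\fc$ and orthogonal to $X$.

\begin{lemma}\label{cross}
If $(R_\fa,\xi)$ is visible, then so is $(R,\xi)$. If $(R,\xi)$ is visible, then so is $(R_\fa,\xi+x')$ for some $x'\in\fz(e)\cap\fg^{S_t}_{-1}$ orthogonal to $\fm$. The first assertion remains true if $(R_\fa,\xi)$ is replaced by $(R_\fa,\xi+x')$.
\end{lemma}

\begin{proof}
Suppose that $(R_\fa,\xi+x')$ is visible. Then $\varphi^{R,\xi}$ is nonzero somewhere on $R_\fa(\A)$, for some $\varphi\in\Pi_X$. This function is left invariant under $R_\fa(F)$, and
$$R_\fa(\A)=R_\fa(F)\,R_\fa(\A^v)\,(R_\fa(F_v)\cap K)$$
by weak approximation. So it is nonzero at a point of $R_\fa(\A^v)$, and $(R,\xi)$ is visible.

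Conversely, if $(R,\xi)$ is visible, Fourier expansion shows that some $(R_\fa,\xi+\eta)$ is visible. Let $X_{-1}\in\fz(e)$ be the component of $X$ of $S_t$-weight $-1$. By \eqref{cong}, we may choose $\eta$ congruent to $X_{-1}$ modulo $\fp$. Since $\fg^{S_t}_{-1}$ is the direct sum of $\fz(e)\cap\fg^{S_t}_{-1}$ and $[\fg_1^{S_t},f]$, we can write $\eta=x'-[Y,f]$, with $x'\in\fz(e)$ and $Y\in\fg_1^{S_t}(F)\cap\varpi\fg(\fo)$. The component at $v$ of $\exp Y\in G(F)$ lies in $K$, so $\exp Y$ preserves $\Pi_X$. Now apply \eqref{conj}.
\end{proof}

In the starred cases we need one more step, which passes from $\fc^+$ to $\fc^-$. It is a global form of a familiar property of split strata for $GL_2$ (compare \cite{B-H}, Section~14).

\begin{lemma}\label{weyl}
In the starred cases, if $(U_h\exp\fc^+,f)$ is visible, then so is $(U_h\exp\fc^-,f)$.
\end{lemma}

\begin{proof}
Let $H=SL_2$ map to $G$ with Lie algebra $\fc$. Let $B_H=T_HN_H$ be its Borel subgroup with $N_H=\exp\fc^+$, let $w\in H(F)$ be the Weyl element, and let $K_H$ be the first congruence subgroup at $v$. Since $X$ projects to $sZ$, the character $\chi_X$ restricts to a character $\chi$ of $K_H$ which is trivial on both root subgroups. On $T_H\cap K_H$ it is nontrivial, and of odd order.

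For $\varphi\in\Pi_X$ let $\Phi$ be the restriction of $\varphi^{U_h,f}$ to $H(\A)$, and let $\Phi_0$ be its constant term along $N_H$. Suppose that $(U_h\exp\fc^-,f)$ is not visible. Then $\Phi_0(wg)=0$ for all $g\in H(\A^v)$. The function $\Phi_0$ is left invariant under $N_H(\A)T_H(F)$, and $T_H(F)$ is dense in $T_H(F_v)$. Hence
\begin{equation}\label{vanish}
\Phi_0=0\quad\text{on}\quad B_H(F_v)\,w\,K_H\times H(\A^v).
\end{equation}

Let $\mu$ be a quasi-character of $T_H(F)\backslash T_H(\A)$, and let $I(\mu)_\chi$ be the subspace of the principal series on which $K_H$ acts by $\chi^{-1}$. A double coset $B_H(F_v)kK_H$ with $k\in H(\fo)$ can support such a vector only if $\Ad(k)Z$ lies in the Lie algebra of $B_H$ modulo $\fp$. This leaves two cosets. The coset $k=1$ requires $\mu=\chi^{-1}$ on $T_H\cap K_H$, and the coset $k=w$ requires $\mu=\chi$ there. These two conditions exclude each other.

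For $\phi\in I(\mu)_\chi$ in the domain of convergence we have
\begin{equation}\label{unfold}
\int\limits_{H(F)\backslash H(\A)}\Phi(g)E(\phi)(g)\,dg=\int\limits_{T_H(F)N_H(\A)\backslash H(\A)}\Phi_0(g)\phi(g)\,dg.
\end{equation}
Since $\Phi$ is rapidly decreasing, the left hand side continues meromorphically in $\mu$. If $\mu=\chi$ on $T_H\cap K_H$, it vanishes identically by \eqref{vanish}. The intertwining operator maps $I(\mu)_\chi$ to $I(\mu^{-1})_\chi$. So by the functional equation of the Eisenstein series, the left hand side also vanishes identically when $\mu=\chi^{-1}$ on $T_H\cap K_H$. Thus the right hand side of \eqref{unfold} is always zero, and Mellin inversion gives $\Phi_0(1)=0$. This holds for all $\varphi\in\Pi_X$, contrary to the hypothesis.
\end{proof}

\begin{proposition}\label{propdist}
The set $\WO(\Pi)$ meets $\mathcal O$.
\end{proposition}

\begin{proof}
We let $t$ decrease from $\sigma$ to $-\tau$, and put $R_t=\exp(\fm+\fg^{S_t}_{>1})$. In the unstarred cases we take $\fm=0$. In the starred cases we take $\fm=\fc^+$ for $t>0$ and $\fm=\fc^-$ for $t<0$, and we omit $t=0$. We claim that for each $t$ some pair $(R_t,f+x_t)$ is visible, where $x_t$ has $S_t$-weights less than $-1$ and is of the following form. For $t\ge0$ it is $0$ or $e_{-\alpha}$. For $t<0$ it lies in the span of the vectors of $V_+$ which correspond to unstarred entries of the table.

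For $-\tau<t<\sigma$ such an element has $S_t$-weights greater than $-2$, by the definition of $\sigma$ and by \eqref{ineq}. Condition \eqref{adm} holds as well. Indeed, in the starred cases $\fm\subset\fg^{S_t}_{>1}$ if $|t|>1$, while the table shows that $x_t=0$ if $|t|\le1$.

The claim holds at $t=\sigma$ by Lemma~\ref{start}. The group $R_t$ does not change at $\sigma$ or at $-\tau$, since the weights there are even. At any other value of $t$ we pass from $R_{t+\epsilon}$ to $R_t$ by the first part of Lemma~\ref{cross}, and from $R_t$ to $R_{t-\epsilon}$ by the second part, with $\fa=\fg_1^{S_t}\cap\fg^Z_{<0}$. Consider the element $x'$ which this introduces. If $t\ge0$, its $Z$-weights are negative. It is then orthogonal to $\fa$, and may be dropped. If $t<0$, it lies in $V_+$, and in the starred cases it is orthogonal to $\fc^-$. So it has the stated form. Finally, in the starred cases $R_{\pm\epsilon}=U_h\exp\fc^\pm$, and we pass through $t=0$ by Lemma~\ref{weyl}. This proves the claim.

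At $t=-\tau$ we obtain a visible pair $(U_{S_{-\tau}},\xi)$ with $\xi\in\fg^{S_{-\tau}}_{-2}(F)$. By \eqref{cong}, $\xi$ is congruent to $X_{-2}$ modulo $\fp$. Hence $\Delta(\xi)\ne0$, so $\xi$ lies in $\mathcal O$ and belongs to $\WO(\Pi)$.
\end{proof}

\section{The Remaining Orbits}\label{remaining}

The orbits which are not distinguished are obtained by deleting nodes from weighted Dynkin diagrams.

\begin{proposition}\label{propface}
Suppose that $\WO(\Pi)$ meets a distinguished orbit $\mathcal O$. Delete from its diagram some nodes with label $2$, and let $\fl$ be the standard Levi subalgebra defined by the remaining nodes. If what remains is the diagram of a nilpotent orbit $\mathcal O'$ of $\fl$, then $\WO(\Pi)$ meets $\mathcal O'$.
\end{proposition}

\begin{proof}
Let $S$ and $h$ be the Dynkin elements of $\mathcal O$ and $\mathcal O'$. After conjugation by $G(F)$, a pair $(U_S,\xi)$ occurs with $\xi\in\fg^S_{-2}$ and $[\fg_0^S,\xi]=\fg^S_{-2}$. Let $f$ be the projection of $\xi$ to $\fl$. Since $\fg_0^S\subset\fl$, we have $[\fg_0^S,f]=\fl\cap\fg^S_{-2}$. Hence $f$ lies in $\mathcal O'$ and belongs to a triple $(e,h,f)$ in $\fl$. The element $Z=S-h$ is central in $\fl$, and $\alpha(Z)=2-\alpha(h)>0$ for each deleted node $\alpha$. So $\xi-f$ has negative $Z$-weights, and Lemma~\ref{deform}(i) applies with $\fm=0$ and $\tau=1$.
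\end{proof}

By the Bala--Carter classification (\cite{C}, Section~5.9), every nilpotent orbit meets a standard Levi subalgebra in a distinguished orbit. If that orbit is regular, Proposition~\ref{propface} applies with $\mathcal O$ the regular orbit of $\fg$. The other non-distinguished orbits arise as follows.

\begin{center}
\begin{tabular}{l|l}
$\mathcal O$ & $\mathcal O'$\\ \hline
$F_4(a_1)$ & $C_3(a_1)$\\
$E_6(a_1)$ & $D_4(a_1)$, $D_5(a_1)$\\
$E_7(a_1)$ & $D_4(a_1)$, $D_4(a_1)+A_1$, $D_5(a_1)$, $D_5(a_1)+A_1$, $D_6(a_1)$, $E_6(a_1)$\\
$E_7(a_2)$ & $D_6(a_2)$\\
$E_7(a_3)$ & $E_6(a_3)$
\end{tabular}
\end{center}

\medskip\noindent
Together with Propositions~\ref{propclass} and \ref{propdist}, this proves Theorem~\ref{th1}.

In type $E_8$ the argument already stops at the subregular orbit. For $\alpha=\alpha_8$ the constituents of $\fg^Z_1$ have dimensions $28$, $18$ and $10$, and the subregular orbit corresponds to $\tau=19$. The constituent of dimension $10$ violates \eqref{ineq}. It does not lie in the centralizer of the triple, so Lemma~\ref{weyl} cannot be used to remove it.

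\end{document}
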